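\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cc}{\mathrm{c}}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\lp}{\mu^{\mathrm{lp}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ha}{\widehat}
\newcommand{\til}{\widetilde}
\newcommand{\sem}{\setminus}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
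\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{SLE Loop Measures and the Four-Point Function\\ of the Conformal Loop Ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the four-point functions of the nested conformal loop ensemble CLE$_\kappa$ in the Riemann sphere for $\kappa\in(8/3,4)$. These are the joint moments of the conformal radii of the outermost loops around four points, on the event that exactly $k$ loops separate the points into two pairs. The main case is $k=0$, where the four loops bound a common cluster and there is no loop along which the sphere can be cut. The answer is a sum, over isotopy classes of simple closed curves, of explicit integrals of Virasoro conformal blocks. For $k=0$ the integrand contains a deformation of the gap function in the McShane--Mirzakhani identity. The proof has three steps. First, we extend the restriction property of the SLE loop measure to the domains cut out by the CLE exploration. Second, we compute the three-point functions of these domains by Liouville quantum gravity and a Wiener--Hopf factorization. Third, we prove that the restriction property implies a conformal block expansion.
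\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}
For $\kappa\in(0,8)$, Zhan \cite{Zhan} constructed a M\"obius invariant measure $\mu^0$ on SLE$_\kappa$ loops in $\ha\C$ and proved that it has the generalized restriction property. For $\kappa\le4$ this settled the existence part of a conjecture of Kontsevich and Suhov \cite{KS}, after special cases in \cite{Wer,BD,KW}. Baverez and Jego \cite{BJ} later proved uniqueness. The conjecture came from conformal field theory. Restriction is the probabilistic form of Virasoro symmetry (\cite{BJ,GQW}), and the purpose of that symmetry is to compute correlation functions.

For $\kappa\in(8/3,4]$, $\mu^0$ is the loop intensity of the nested conformal loop ensemble (\cite{She,SW,KW,ACSW1}), the conjectured scaling limit of the critical $O(n)$ model. The case $\kappa=3$ describes Ising spin interfaces. The basic correlation functions of CLE are the joint moments of the conformal radii of loops around marked points. Schramm, Sheffield and Wilson \cite{SSW} computed the one-point function in a disk. Ang, Cai, Sun and Wu \cite{ACSW1,ACSW2} computed the two-point and three-point functions in the sphere; the latter is the imaginary DOZZ formula. In these cases conformal covariance determines the dependence on the points.

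Four points have a cross-ratio, and conformal blocks are expected to appear. Four-point functions of loop models have been studied by the conformal bootstrap in \cite{Rib,NRJ}, and a general formula is proposed in \cite{Full}. Cai, Jin, Sun and Wu \cite{CJSW} approach correlation functions through a KPZ relation for conformal blocks. The work closest to ours in method is that of Jin, Sun and Wu \cite{JSW}. They derive two-point functions of CLE in a disk by cutting along a loop and expanding in the Virasoro modules of \cite{BJ}. As they point out, this expansion is applied formally, outside the class of functions for which it has been proved.

Cutting along a loop has a second limitation in the sphere. With positive probability no loop separates the four points into pairs. This is the event that the outermost loops around the four points bound a common cluster, so it is the part of the four-point function that describes connectivity. To our knowledge no exact formula for it has been proved for these ensembles.

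We treat this event in the way that McShane \cite{McS} and Mirzakhani \cite{Mir} treat the constant function on a moduli space. We explore from one marked point until a pair of pants appears, and sum over its isotopy class. The CLE exploration takes the place of their geodesics.

\subsection{Main results}
Fix $\kappa\in(8/3,4)$. Let $\beta=2/\sqrt\kappa$, $Q=\beta+\beta^{-1}$, $P_0=(\beta-\beta^{-1})/2$, and
\[
\cc=1-24P_0^2,\qquad \Delta(P)=P^2-P_0^2,\qquad w(P)=2\cos(2\pi\beta P),\qquad n=w(P_0).
\]
Then $\cc$ is the central charge and $n=-2\cos(4\pi/\kappa)$ is the loop weight. Let $\Delta_*=\Delta(\frac1{4\beta})>0$; the CLE carpet has dimension $2-2\Delta_*$.

Consider a nested CLE$_\kappa$ in $\ha\C$, distinct points $z_1,z_2,z_3\in\C$, and $z_4=\infty$. Among the loops that separate $z_i$ from the other three points, let $\eta_i$ be the outermost one as seen from $z_i$. Let $r_i$ be the conformal radius of $\eta_i$ at $z_i$, using the coordinate $1/z$ at $\infty$. Let $N$ be the number of loops that separate the four points into two pairs.

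The answer involves two special functions, built from the double gamma function $\Gamma_\beta$ (normalized as in \cite{ACSW2}). With $\eps$ running over $\{\pm1\}^3$, let
\begin{align}
\cC(P_1,P_2,P_3)&=C_\beta\,\frac{\prod_{i=1}^3\Gamma_\beta(\beta+2P_i)\Gamma_\beta(\beta-2P_i)/w(P_i)}{\prod_\eps\Gamma_\beta(\frac Q2+\eps_1P_1+\eps_2P_2+\eps_3P_3)},\label{DOZZ}\\
I(P,P_3,P_4)&=-\frac1{4\pi P_4}\sum_\eps\eps_1\eps_3\,\frac{\Gamma_\beta'}{\Gamma_\beta}\Big(\frac Q2+\eps_1P+\eps_2P_3+\eps_3P_4\Big),\label{I}
\end{align}
where $C_\beta$ is fixed by $\cC(P_0,P_0,P_0)=1$. The first is the imaginary DOZZ constant. For the second, the integral representation of $\log\Gamma_\beta$ gives
\begin{equation}
I(P,P_3,P_4)=\frac1{\pi P_4}\int_0^\infty\frac{\sinh(2Pu)\cosh(2P_3u)\sinh(2P_4u)}{\sinh(\beta u)\sinh(u/\beta)}\,du\label{I-int}
\end{equation}
when $|\Ree P|+|\Ree P_3|+|\Ree P_4|<Q/2$. Define
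\begin{equation}
E_0(P)=\frac{w(P)}n\Big(1-\cot(2\pi\beta P)\,I(P,P_3,P_4)\Big),\qquad E_k(P)=\Big(\frac n{w(P)}\Big)^{k-1},\quad k\ge1.\label{E}
\end{equation}

Let $x(q)=\theta_2(q)^4/\theta_3(q)^4=16q+\cdots$ be the modular function on the unit disk $\D$. For $x\ne0,1$, the solutions of $x(q)=x$ label the isotopy classes of simple loops separating $\{0,x\}$ from $\{1,\infty\}$. Let $\bF_\lambda(q)$ be the product of the holomorphic and antiholomorphic conformal blocks with internal weight $\lambda$ and external weights $\Delta_i=\Delta(P_i)$ at $0,x(q),1,\infty$; see Section \ref{blocks}. For $p>0$ large, put
\begin{multline}
S_k(P_1,P_2,P_3,P_4;q)=\frac{\beta\tan(\pi\beta^2)}{i\sin(\pi/\beta^2)}\\
\times\int_{\R+ip}E_k(P)\sin\Big(\frac{2\pi P}\beta\Big)\,\cC(P_1,P_2,P)\,\cC(P,P_3,P_4)\,\bF_{\Delta(P)}(q)\,dP.\label{S}
\end{multline}

\begin{Theorem}\label{main}
Let $\kappa\in(8/3,4)$, let $k\ge0$ be an integer, and let $\Delta_i=\Delta(P_i)\in(-\infty,\Delta_*)$ for $1\le i\le4$.
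\begin{enumerate}[label=(\roman*)]
\item ({\bf Convergence}) For all large $p$, the integral (\ref{S}) converges absolutely and does not depend on $p$. It is a continuous nonnegative function of $q\in\D\sem\{0\}$.
\item ({\bf Four-point function}) With $(i,j,l)$ running over the three cyclic permutations of $(1,2,3)$,
\begin{multline}
\EE\Big[\prod_{m=1}^4r_m^{-2\Delta_m};\,N=k\Big]\\
=\sum_{(i,j,l)}|z_l-z_i|^{2(\Delta_4-\Delta_1-\Delta_2-\Delta_3)}\sum_{q:\ x(q)=\frac{z_j-z_i}{z_l-z_i}}S_k(P_i,P_j,P_l,P_4;q).\label{four}
\end{multline}
\end{enumerate}
\end{Theorem}

The equality holds in $[0,\infty]$. The radii are bounded, so both sides are finite when all $\Delta_i\le0$, and these values determine the joint law of $(N,r_1,r_2,r_3,r_4)$. Each term on the right is the contribution of an explicit event; see Theorem \ref{term}. The case $k=0$ is the main result. For $k\ge1$ the integrals have the shape suggested by \cite{JSW,CJSW,Full}, and they come out of the same proof.

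Taking all $P_i=P_0$ gives the law of $N$. Summing over $k$ then gives an identity for conformal blocks in which no random object appears.

\begin{Corollary}\label{McShane}
For all $x\in\C\sem\{0,1\}$,
\[
\sum_{y\in(x,\ \frac{x-1}x,\ \frac1{1-x})}\ \sum_{q:\ x(q)=y}\ \sum_{k\ge0}S_k(P_0,P_0,P_0,P_0;q)=1.
\]
\end{Corollary}

The relation with hyperbolic geometry can be read off from the kernel. Put $(P,P_3,P_4)=\frac{i\beta}{4\pi}(\ell,\ell_3,\ell_4)$ in (\ref{I-int}) and let $\beta\to\infty$. Then
\[
1+iI\ \longrightarrow\ 1-\frac1{\ell_4}\log\frac{\cosh\frac{\ell_3}2+\cosh\frac{\ell+\ell_4}2}{\cosh\frac{\ell_3}2+\cosh\frac{\ell-\ell_4}2}.
\]
Mirzakhani's identity says that this function sums to $1$ over the interior simple closed geodesics of a four-holed sphere. A similar deformation of her kernel occurs in the volume recursion of \cite{CEMR}.

We do not treat $\kappa=4$ or $\kappa\in(4,8)$. Two further questions that we leave open are stated in Remarks \ref{Liouville} and \ref{cluster}.

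Section \ref{Prelim} collects the results that we use. In Section \ref{Distortion} we show that the domain cut out by the exploration inherits the restriction property of $\mu^0$. In Section \ref{Kernel} we compute its three-point function, which produces $I$. In Section \ref{Expansion} we derive the conformal block expansion from restriction. Section \ref{Four} proves Theorem \ref{main}. The appendix proves a growth estimate for conformal blocks.

\section{Preliminaries}\label{Prelim}
\subsection{Symbols and notation}
Let $\N=\{0,1,2,\dots\}$ and $\Delta_{12}=\Delta_1+\Delta_2$. We write $f\cdot M$ for the measure with density $f$ with respect to $M$, and $W(M)$ for a pushforward. Complements are taken in $\ha\C$, and $Sf$ is the Schwarzian derivative of $f$.

Let $r(\Omega,z)$ be the conformal radius of a simply connected domain $\Omega\subsetneq\C$ at $z$. If $0\in\Omega$, we write $r=r(\Omega,0)$, and let $\phi$ be the conformal map of $\Omega$ onto $\D$ with $\phi(0)=0$ and $\phi'(0)=1/r$. For a simple loop $\eta\subset\C$, let $D_\eta$ be its inside, and let $r_\infty(\eta)$ be the reciprocal of its logarithmic capacity. We have $r_\infty(\eta)\le4/\mathrm{diam}(\eta)$ and $r(D_\eta,0)r_\infty(\eta)\le1$.

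The map $x:\D\sem\{0\}\to\C\sem\{0,1\}$ is the covering associated with a small loop around $0$. So if $0\in\Omega\subset\C\sem\{1\}$, the local inverse of $x$ at $0$ extends to a univalent map $q_\Omega:\Omega\to\D$. The point $q_\Omega(x)$ labels the class of a loop in $\Omega$ that surrounds $0$ and $x$.

Let $\lp$ be the Brownian loop measure of \cite{LW}, and $\mathcal L_D(A,B)$ the set of loops in $D$ that meet $A$ and $B$. Let $\Lambda^*(A,B)$ be the normalized mass, defined in \cite{FL}, of the loops in $\ha\C$ that meet $A$ and $B$. For a nonpolar compact set $K\subset\Omega\subset D$,
\begin{equation}
\Lambda^*(\Omega^c,K)=\Lambda^*(D^c,K)+\lp(\mathcal L_D(D\sem\Omega,K)).\label{additive}
\end{equation}

By a \emph{distortion} we mean a conformal map $W$ from $U=\{|z|>\eps\}\cup\{\infty\}$, $\eps<1$, onto a domain $V\not\ni0$, with $W(z)\sim W'(\infty)z$ at $\infty$. For $\Omega\supset U^c$ we put $W\Omega=W(\Omega^c)^c$. Let $v$ be a Laurent polynomial of degree at most $1$, let $W_t=\mathrm{id}+tv$ for small $t\in\C$, and let $V_t=W_t(U)$. By \cite[Proposition 3.1]{GQW},
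\begin{equation}
\Lambda^*((W_t\Omega)^c,V_t^c)-\Lambda^*(\Omega^c,U^c)=\tfrac13\Ree\big[t\Res_0(v\,S\phi)\big]+o(t).\label{variation}
\end{equation}
That proposition concerns Jordan domains, and allows any vector field holomorphic near the boundary if the residue is replaced by a contour integral. Its integrated form extends to all $\Omega$ by exhaustion and (\ref{additive}).

\subsection{The SLE loop measure and CLE}
We normalize $\mu^0$ to be the loop intensity of the nested CLE$_\kappa$ in $\ha\C$, which is possible by \cite[Theorem 1.1]{ACSW1}. If a loop is chosen by counting measure, then given this loop the remaining loops form independent nested CLEs on its two sides (\cite{KW,ACSW1}). We call this the \emph{Palm formula}.

The restriction property \cite[Theorem 5.1]{Zhan} says that for a conformal map $W$ from $U$ onto $V$,
\begin{equation}
W\big(\one_{\{\eta\subset U\}}e^{\frac\cc2\Lambda^*(\eta,U^c)}\cdot\mu^0\big)=\one_{\{\eta\subset V\}}e^{\frac\cc2\Lambda^*(\eta,V^c)}\cdot\mu^0.\label{restriction}
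\end{equation}
The coefficient is written as $\cc$ in \cite{Zhan}. It is $\cc/2$ for the normalization of $\lp$ used here and in \cite{BJ,GQW}.

\begin{Proposition}\label{known}
Let $\lambda=\Delta(P)$ and $\Delta_i=\Delta(P_i)$ have nonpositive real parts.
\begin{enumerate}[label=(\roman*)]
\item (\cite{SSW}) If $\eta$ is the outermost loop around $z$ of a CLE$_\kappa$ in $\Omega$, then
\[\EE[r(D_\eta,z)^{-2\lambda}]=\frac n{w(P)}\,r(\Omega,z)^{-2\lambda}.\]
\item (\cite[Theorem 1.3]{ACSW1}) We have
\begin{align}
R(\lambda)&:=\int\one_{\{0\in D_\eta,\ 1\le r_\infty(\eta)\le e\}}\big(r(D_\eta,0)r_\infty(\eta)\big)^{-2\lambda}\mu^0(d\eta)\nonumber\\
&=\frac{\sin(\pi/\beta^2)}{\pi^2\tan(\pi\beta^2)}\cdot\frac{2\pi P/\beta}{\sin(2\pi P/\beta)}.\label{R}
\end{align}
\item (\cite[Theorem 1.4 and Section 8]{ACSW2}) For the three points $0,1,\infty$, let $r_i$ be the conformal radius of the outermost loop that separates the $i$-th point from the other two. Then $\EE[\prod_{i=1}^3r_i^{-2\Delta_i}]=\cC(P_1,P_2,P_3)$.
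\end{enumerate}
\end{Proposition}

The theorem cited in (ii) gives $R(\lambda)/R(0)$. The number $R(0)$ is the density of loops per unit of logarithmic radius. By (i) and the renewal theorem it equals $(\beta^2-1)/(\pi\beta^2\tan(\pi\beta^2))$.

\subsection{The exploration tree}\label{tree}
We use the SLE$_\kappa(\kappa-6)$ exploration tree in which all loops are traced in the same direction (\cite{She,WW,MSW1,MSW2}). It starts from a boundary point of a simply connected domain, is conformally invariant, and traces all outermost CLE loops.

In a chordal chart with driving function $\xi_t$ and force point $o_t$, put $X=\xi-o$ and $\bar\xi=(2\xi+(\kappa-6)o)/(\kappa-4)$. The principal value definition of the process in \cite{She} amounts to $X\ge0$ and
\begin{equation}
d\bar\xi_t=\frac{2\sqrt\kappa}{\kappa-4}\,dB_t,\qquad d(X_t^2)=2\sqrt\kappa\,X_t\,dB_t+(3\kappa-8)\,dt.\label{SDE}
\end{equation}
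This system has a unique solution, since $X^2/\kappa$ is a squared Bessel process. While $X\ne0$, the curve is a chordal SLE$_\kappa$ aimed at the force point, and it is tracing a loop. The points visited when $X=0$ form the \emph{trunk}. The branch towards an interior point $z$ is a concatenation of chordal pieces, the target being changed before it is cut off from $z$.

Two points follow the same branch until they are separated. The branching is binary: at that time the unexplored domain splits into exactly two simply connected domains. This happens either because the trunk touches the boundary of the unexplored domain, or because a loop is completed, in which case one of the two domains is its inside. In both cases the tip and the force point coincide. Given the exploration so far, the loops in the two domains form independent nested CLEs.

\subsection{Conformal blocks}\label{blocks}
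Let $\cV_\lambda$ be the Verma module with central charge $\cc$ and highest weight vector $v_0$ of weight $\lambda$. By the Kac determinant formula, it is irreducible unless $\lambda$ lies in a countable subset of $[-P_0^2,\infty)$, the set of Kac weights. If it is irreducible, there are unique vectors $v_j$ of level $j$ such that
\begin{equation}
L_mv_j=(\lambda+j-m+m\Delta_2-\Delta_1)v_{j-m},\qquad m\ge1,\label{OPE}
\end{equation}
where $v_j=0$ for $j<0$. Let $\omega$ be the linear form on $\cV_\lambda$ with $\omega(v_0)=1$ and
\begin{equation}
\omega(L_{-m}v)=(h+m\Delta_3-\Delta_4)\omega(v),\qquad m\ge1,\quad L_0v=hv.\label{omega}
\end{equation}
The conformal block \cite{BPZ} is the formal series $F_\lambda(x)=x^{\lambda-\Delta_{12}}\sum_j\omega(v_j)x^j$. Write
\[
F_\lambda(x(q))=(16q)^{\lambda-\Delta_{12}}H_\lambda(q),\qquad H_\lambda(q)=\sum_{j\ge0}H_j(\lambda)q^j,
\]
and set $\bF_\lambda(q)=|16q|^{2(\lambda-\Delta_{12})}H_\lambda(q)H_\lambda(\bar q)$. Each $H_j$ is rational in $\lambda$ and polynomial in the $\Delta_i$, with real coefficients. The next proposition is proved in the appendix.

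\begin{Proposition}\label{growth}
Let $(\Delta_1,\dots,\Delta_4)$ range over a compact subset of $\C^4$. There is $p_0\ge1$ such that for every $\rho\in(0,1)$ there is $C<\infty$ with
\[|H_j(\Delta(P))|\le\rho^{-j}e^{C|P|},\qquad j\ge0,\quad\Imm P\ge p_0.\]
\end{Proposition}

\section{The Exploration Under Conformal Distortion}\label{Distortion}
Fix $\Delta_3,\Delta_4\le0$. Sample $\eta$ from $\mu^0$ restricted to $\{0,1\in D_\eta\}$. Choose a point on $\eta$ by harmonic measure from $\infty$, and run the exploration of $D_\eta$ from this point towards $0$. Discard the outcome if a loop around both $0$ and $1$ is completed. Otherwise, stop at the time $T$ when $0$ and $1$ are separated. Let $\Omega\ni0$ and $\Omega'\ni1$ be the two domains. The splitting has \emph{type} $0$ if it is made by the trunk, type $1$ if $\Omega$ is the inside of a loop, and type $2$ if $\Omega'$ is the inside of a loop.

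Let $M_j$ be the ``law'' of $\Omega$ on the event that the type is $j$, weighted by $r(\Omega',1)^{-2\Delta_3}r_\infty(\eta)^{-2\Delta_4}$. Let $C_j(\lambda)=\int r^{-2\lambda}dM_j$. Write $\lambda=\Delta(P)$, $w=w(P)$ and $w_3=w(P_3)$. The Palm formula and Proposition \ref{known} (i, iii) give
\begin{equation}
\cC(P,P_3,P_4)=\frac{n^2}{ww_3}C_0(\lambda)+\frac n{w_3}C_1(\lambda)+\frac nwC_2(\lambda),\qquad\Ree\lambda\le0.\label{three}
\end{equation}
In particular, each $M_j$ is finite.

\begin{Definition}
A finite measure $M$ on simply connected domains $\Omega$ with $0\in\Omega\subset\C\sem\{1\}$ is \emph{covariant} if, for every distortion $W:U\to V$ with $W(1)=1$,
\begin{equation}
W\big(\one_{\{\Omega\supset U^c\}}e^{\frac\cc2\Lambda^*(\Omega^c,U^c)}\cdot M\big)=\frac{|W'(1)|^{2\Delta_3}}{|W'(\infty)|^{2\Delta_4}}\,\one_{\{\Omega\supset V^c\}}e^{\frac\cc2\Lambda^*(\Omega^c,V^c)}\cdot M.\label{covariant}
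\end{equation}
\end{Definition}

\begin{Proposition}\label{cov}
The measures $M_0$, $M_1$ and $M_2$ are covariant.
\end{Proposition}
\begin{proof}
Fix $D=D_\eta\supset U^c$ and a starting point. Let $\PP_D$ be the law of the exploration up to $T$, restricted to the outcomes that are not discarded. Define $\PP_{WD}$ in the same way, using the image of the starting point. We claim that
\begin{multline}
W\big(\one_{\{\Omega\supset U^c\}}e^{\frac\cc2\lp(\mathcal L_D(D\sem\Omega,U^c))}\cdot\PP_D\big)\\
=\one_{\{\Omega\supset V^c\}}e^{\frac\cc2\lp(\mathcal L_{WD}(WD\sem\Omega,V^c))}\cdot\PP_{WD}.\label{explore}
\end{multline}

Work in a chordal chart, before the curve meets $U^c$. Let $W_t$ be the map induced by $W$ between the two uniformized unexplored domains, extended across $\R$ by reflection. Put
\[
Y_t=\Big(\frac{W_t'(\xi_t)W_t'(o_t)(\xi_t-o_t)^2}{(W_t(\xi_t)-W_t(o_t))^2}\Big)^{\frac{6-\kappa}{2\kappa}}\exp\Big(-\frac\cc6\int_0^tSW_s(\xi_s)\,ds\Big).
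\]
Both factors are unchanged by M\"obius changes of either chart, so $Y$ is defined along the whole branch.

Suppose first that $X\ne0$. After the force point is sent to $\infty$, $Y$ is the restriction martingale of chordal SLE$_\kappa$; see \cite{LSW} and \cite[Appendix A]{Zhan}. Thus $Y$ has no drift, and weighting by $Y$ makes the image curve an SLE$_\kappa$ aimed at the image of the force point. In other words, the two processes
\[
\frac{2W_t(\xi_t)+(\kappa-6)W_t(o_t)}{\kappa-4},\qquad\big(W_t(\xi_t)-W_t(o_t)\big)^2
\]
then have the coefficients in (\ref{SDE}), after the time change with speed $W_t'(\xi_t)^2$.

We check that the zero set of $X$ contributes nothing. These two processes and $Y$ are of the form $f_t(\bar\xi_t,X_t)$, where $f_t$ is adapted, $C^1$ in $t$, and smooth in space. Taylor expansion shows that $\partial_Xf_t=0$ at $X=0$ in all three cases. Apply It\^o's formula with $X$ replaced by $X^\delta=\sqrt{X^2+\delta}$. The drift of $X^\delta$ is $O(1/X^\delta)$, while $\partial_Xf_t=O(X^\delta)$. So all coefficients are locally bounded, uniformly in $\delta$. The zero set has Lebesgue measure zero. Letting $\delta\to0$, we find that the formulas computed for $X\ne0$ hold at all times.

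Hence $Y$ is a local martingale. By Girsanov's theorem and uniqueness for (\ref{SDE}), weighting by $Y$ makes the image curve an exploration of $WD$. The first factor of $Y$ equals $1$ at the times $0$ and $T$. By the Brownian bubble computation in \cite[Appendix A]{Zhan}, the second factor at time $T$ is the ratio of the two exponential weights in (\ref{explore}). We localize by stopping when $Y$ is large or the curve is close to $U^c$. On $\{\Omega\supset U^c\}$ these stopping times eventually exceed $T$, so (\ref{explore}) follows by monotone convergence.

Now combine (\ref{explore}) with (\ref{restriction}) and (\ref{additive}). The map $W$ preserves harmonic measure from $\infty$ and the type. It multiplies $r(\Omega',1)$ by $|W'(1)|$ and divides $r_\infty(\eta)$ by $|W'(\infty)|$. This gives (\ref{covariant}).
\end{proof}

\section{The Splitting Kernel}\label{Kernel}
Formula (\ref{three}) gives one combination of $C_0,C_1,C_2$. We need a second one.

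\begin{Theorem}[Splitting by a loop]\label{split}
For $\Delta_3,\Delta_4\le0$ and $\Ree\lambda\le0$,
\begin{equation}
\frac n{w_3}\,C_1(\lambda)=\cot(2\pi\beta P)\,I(P,P_3,P_4)\,\cC(P,P_3,P_4).\label{C1}
\end{equation}
\end{Theorem}

We follow the strategy of \cite{AHS2,ACSW2} and place the curves on an independent Liouville quantum gravity surface. Let $\gamma=\sqrt\kappa$ and $a=\beta^2\in(1,3/2)$. Let $\mathcal A$ be the quantum area multiplied by $\sin(\pi\gamma^2/4)$. Let $\QD(\ell)$ be the measure on quantum disks of boundary length $\ell$, and $\QD(\ell)^\#$ its normalization. Let $\mathcal M(\alpha;\ell)$ be the Liouville disk of boundary length $\ell$ with an interior $\alpha$-insertion. Let $K_\nu$ be the modified Bessel function. We use four known facts.

\begin{enumerate}[label=(\alph*)]
\item (Disks; \cite{AHS1,ARS}.) The mass of $\QD(\ell)$ is proportional to $\ell^{-2-a}$. Marking a point by quantum area gives a constant multiple of $\mathcal M(\gamma;\ell)$. We have
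\[\QD(\ell)^\#[e^{-\mathcal A}]=\bar K(\ell):=\frac{2^{1-a}}{\Gamma(a)}\,\ell^aK_a(\ell).\]
For $0<P<\beta/2$, $\mathcal M(Q-2P;\ell)[e^{-\mathcal A}]$ is proportional to $K_{2\beta P}(\ell)/\ell$.

\item (Welding; \cite{AHS1,AHS2}.) Cutting a quantum sphere along an independent loop from $\mu^0$ gives a constant multiple of $\int_0^\infty\ell\,\QD(\ell)\times\QD(\ell)\,d\ell$, welded at uniformly chosen boundary points. A quantum sphere with three points marked by area and sent to $0,1,\infty$ is a constant multiple of the Liouville field with three $\gamma$-insertions.

\item (Exploration; \cite{MSW2}.) Explore an independent CLE on a sample of $\QD(\ell_0)^\#$ from a uniform boundary point. Given their boundary lengths, the domains produced are independent quantum disks. In a suitably normalized quantum time, the lengths form a binary growth-fragmentation. A domain of length $\ell$ splits by the trunk into lengths $u<\ell/2$ and $\ell-u$, or by a loop into lengths $u$ (inside) and $\ell+u$, at the respective rates
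\[
\Big(\frac\ell{u(\ell-u)}\Big)^{1+a}du,\qquad\frac n2\Big(\frac\ell{u(\ell+u)}\Big)^{1+a}du.
\]
Let $\zeta$ be the strictly $a$-stable process started at $\ell_0$ with L\'evy measure $(\one_{u<0}+\frac n2\one_{u>0})|u|^{-1-a}du$. Up to time $t$, the length along the branch that always follows the longer piece has the law of $\zeta$, restricted to the event that $\zeta$ never jumps below half of its value, and weighted by $(\ell_0/\zeta_t)^{1+a}$.

\item (Changing an insertion; \cite{ARS,ACSW2}.) Suppose that a welding identity exhibits the domain around a $\gamma$-insertion as a sample of $\mathcal M(\gamma;\ell)$, independent of the rest given $\ell$. Up to a constant, the identity stays true if $\gamma$ is replaced by $\alpha=Q-2P$ on both sides, and the curves are weighted by the conformal radius of that domain to the power $\alpha(Q-\frac\alpha2)-2=-2\Delta(P)$. This is Girsanov's theorem, applied to a small circle average in the uniformizing coordinate of the domain.
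\end{enumerate}

\begin{proof}[Proof of Theorem \ref{split}]
Both sides of (\ref{C1}) are meromorphic in $(\lambda,\Delta_3,\Delta_4)$ where the real parts are negative, and the left side is continuous up to the boundary. So we may assume that $P,P_3,P_4\in(0,P_0)$. Let $(\nu,\nu_3,\nu_4)=2\beta(P,P_3,P_4)\in(0,\frac12)^3$.

\emph{Step 1: reduction to boundary lengths.} Define a measure $\cN$ on $(0,\infty)$ by
\begin{equation}
\cN(d\ell)=\int_0^\infty\frac{K_{\nu_4}(\ell_0)}{\ell_0}\,\EE_{\ell_0}\Big[\int_0^\infty\one_{\{\inf_{s\le t}\zeta_s>0,\ \zeta_t\in d\ell\}}\prod_{s\le t}\bar K(|\zeta_s-\zeta_{s-}|)\,dt\Big]d\ell_0.\label{N}
\end{equation}
We claim that $(C_0,C_1,C_2)$ is proportional to $(\Theta_0,\Theta_1,\Theta_2)$, where
\begin{align*}
\Theta_0&=\int\cN(d\ell)\int_0^\ell K_\nu(u)K_{\nu_3}(\ell-u)\,du,\\
\Theta_1&=\frac n2\int\cN(d\ell)\int_0^\infty K_\nu(u)K_{\nu_3}(\ell+u)\,du,
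\end{align*}
and $\Theta_2$ is $\Theta_1$ with $\nu$ and $\nu_3$ exchanged.

Use (b) with one marked point outside $\eta$ and two inside, and explore the inside. Unless the two points lie in the same outermost loop, which is the discarded case, exactly one splitting of the tree separates them. So we may sum over all splittings and mark one point in each of the two pieces. By (a) and (c), a marked piece of length $u$ has measure proportional to $u^{2+a}\mathcal M(\gamma;u)$. Change the three insertions by (d), and integrate $e^{-\mathcal A}$.

On the sphere, the field and the curves are independent. The result is $C_j(\lambda)$ times a Liouville three-point function. This factor does not depend on $j$. It is positive and finite because the Seiberg bounds $P,P_3,P_4>0$ and $P+P_3+P_4<Q/2$ hold (\cite{DKRV}).

In terms of lengths, the loop $\eta$ and its outside contribute $K_{\nu_4}(\ell_0)\ell_0^{-2-a}d\ell_0$. Each piece cut off before the splitting contributes $\bar K$ of its length, and this length is the size of the corresponding jump. The two marked pieces, of lengths $u$ and $u'$, contribute $(uu')^{1+a}K_\nu(u)K_{\nu_3}(u')$. After multiplication by the splitting rate this becomes $\ell^{1+a}K_\nu(u)K_{\nu_3}(u')$, with a factor $n/2$ for a loop.

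It remains to sum over the branches that lead to the splitting. The rate at which a branch passes to the shorter piece of a trunk splitting equals the rate of that jump for $\zeta$, times the change in the weight $\zeta^{-1-a}$. Summing over the number of such passages, we find that the sum over branches is the law of $\zeta$, restricted to stay positive and weighted by $(\ell_0/\ell)^{1+a}$. The powers of $\ell$ cancel, and the claim follows.

\emph{Step 2: Wiener--Hopf factorization.} We show that
\begin{equation}
\int e^{-\ell\cosh t}\cN(d\ell)=\text{const}\cdot\frac{\sinh(\nu_4t)}{\sinh(at)},\qquad t\ge0.\label{N-hat}
\end{equation}
The computation is a probabilistic version of the solution of the $O(n)$ loop equation (cf.\ \cite{EK}). We use
\begin{equation}
K_\sigma(\ell)=\int_0^\infty e^{-\ell\cosh s}\cosh(\sigma s)\,ds,\qquad\int_0^\infty e^{-\ell\cosh t}K_\sigma(\ell)\,d\ell=\frac{\pi\sinh(\sigma t)}{\sin(\pi\sigma)\sinh t}.\label{Bessel}
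\end{equation}
The second formula holds for $|\sigma|<1$, and for other noninteger $\sigma$ as a finite part. Since $K_a(u)/u=(K_{a+1}(u)-K_{a-1}(u))/(2a)$, the finite part of $\int_0^\infty e^{-u\cos\theta}K_a(u)\,du/u$ is $-\pi\cos(a\theta)/(a\sin\pi a)$.

We have $\bar K(u)=1+O(u^2)$. So the product in (\ref{N}) turns $\zeta$ into a L\'evy process killed at an exponential time. For $y=\cos\theta\in i\R$, the logarithm of its transform $\EE_0[e^{-y\zeta_1}]$ is
\[
\int_0^\infty\Big[\big(e^{yu}\bar K(u)-1-yu\big)+\frac n2\big(e^{-yu}\bar K(u)-1+yu\big)\Big]\frac{du}{u^{1+a}}.
\]
Since $n/2=-\cos\pi a$, this is a positive multiple of
\[-\frac{\cos(a(\pi-\theta))-\cos(\pi a)\cos(a\theta)}{\sin\pi a}=-\sin(a\theta).\]
Write $\sin(a\theta)=\Upsilon_-(y)\Upsilon_+(y)$ with $\Upsilon_-(y)=\sqrt{1-y}$. Then
\[\Upsilon_+(\cosh t)=\frac{\sinh(at)}{\sqrt2\sinh(t/2)}.\]
Because $a<2$, $\Upsilon_\pm$ is holomorphic and has no zeros on $\{\pm\Ree y\ge0\}$. These functions and their reciprocals grow at most polynomially there. The same is true of the Wiener--Hopf factors of the killed process (\cite[Chapter VI]{Ber}). By Liouville's theorem the two factorizations agree up to constants.

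At the killing time, therefore, $\ell_0-\inf\zeta$ has density $e^{-s}/\sqrt{\pi s}$. The variable $\zeta-\inf\zeta$ is independent of it, and has Laplace transform proportional to $1/\Upsilon_+$. Integration by parts in (\ref{Bessel}) gives
\[\frac{K_{\nu_4}(\ell)}\ell=\frac1{\nu_4}\int_0^\infty e^{-\ell\cosh s}\sinh(\nu_4s)\sinh s\,ds.\]
So under the measure in (\ref{N}), the infimum $m>0$ has density proportional to
\[
2\int_0^\infty e^{-m\cosh s}\sinh(\nu_4s)\sinh(s/2)\,ds=K_{\nu_4+1/2}(m)-K_{\nu_4-1/2}(m).
\]
By (\ref{Bessel}), its Laplace transform at $\cosh t$ is proportional to $\sinh(\nu_4t)/\sinh(t/2)$. Dividing by $\Upsilon_+$ gives (\ref{N-hat}). We rescale $\cN$ so that the constant is $1$.

\emph{Step 3: the three integrals.} Let
\[J(\nu,\nu_3)=\int_0^\infty\frac{\sinh(\nu t)\cosh(\nu_3t)\sinh(\nu_4t)}{\sinh t\,\sinh(at)}\,dt.\]
Formulas (\ref{N-hat}) and (\ref{Bessel}) give $\Theta_1=\frac n2\frac\pi{\sin\pi\nu}J(\nu,\nu_3)$. Since $w=2\cos\pi\nu$,
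\begin{equation}
\frac wn\Theta_1=\pi\cot(\pi\nu)J(\nu,\nu_3),\qquad\frac{w_3}n\Theta_2=\pi\cot(\pi\nu_3)J(\nu_3,\nu).\label{Theta}
\end{equation}
The Laplace transform of the convolution $K_\nu*K_{\nu_3}$ is a product of two transforms from (\ref{Bessel}). It is holomorphic in $y=\cosh t\in\C\sem(-\infty,-1]$ and vanishes at infinity. Near $-1$ it equals $\pi^2/(2(y+1))+O(|y+1|^{-1/2})$. Cauchy's formula around the cut gives
\begin{multline*}
K_\nu*K_{\nu_3}(\ell)=\frac{\pi^2}2e^{-\ell}-\pi\int_0^\infty\frac{e^{-\ell\cosh t}}{\sinh t}\Big[\cot(\pi\nu)\sinh(\nu t)\cosh(\nu_3t)\\
+\cot(\pi\nu_3)\sinh(\nu_3t)\cosh(\nu t)\Big]dt.
\end{multline*}
Integrating against $\cN$ and using (\ref{Theta}), we get
\[\Theta_0+\frac wn\Theta_1+\frac{w_3}n\Theta_2=\frac{\pi^2\nu_4}{2a}.\]
By (\ref{three}) and Step 1,
\[
\frac{nC_1(\lambda)}{w_3\,\cC(P,P_3,P_4)}=\frac{(w/n)\Theta_1}{\Theta_0+(w/n)\Theta_1+(w_3/n)\Theta_2}=\frac{2a}{\pi\nu_4}\cot(\pi\nu)J(\nu,\nu_3).
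\]
The substitution $u=\beta t$ and (\ref{I-int}) turn this into (\ref{C1}).
\end{proof}

\section{Covariant Measures and Conformal Blocks}\label{Expansion}
Let $M$ be a covariant measure, let $\Delta_1,\Delta_2\in\R$, and let $b:(0,1)\to[0,\infty)$ be measurable. Put
\begin{align}
A(\Omega;x)&=\one_{\{x\in\Omega\}}|\phi'(0)|^{2\Delta_1}|\phi'(x)|^{2\Delta_2}\,b(|\phi(x)|),\label{A}\\
Z[A,M](q)&=\int\one_{\{q\in q_\Omega(\Omega)\}}A(\Omega;x(q))\,M(d\Omega).\nonumber
\end{align}
Thus $Z[A,M]$ is a four-point function restricted to one isotopy class. The associated three-point functions are
\[
C_A(\lambda)=\int\one_{\{0\in D_\eta\}}A(D_\eta;1)\,r_\infty(\eta)^{-2\lambda}\mu^0(d\eta),\qquad C_M(\lambda)=\int r^{-2\lambda}\,dM.
\]
Assume that $C_A(0)<\infty$. Both radii are at most $4$, so both functions are holomorphic for $\Ree\lambda<0$.

Fix $p\ge p_0$ and let $\lambda_1=\Delta(ip)$. By a \emph{test function} we mean $\Phi(q)=\chi(|q|^2)|q|^{2\Delta_{12}-2}q^k$ with $k\in\N$, or its conjugate. Here $\chi\in C_c^\infty((0,1))$ is nonnegative, and $\ha\chi(\lambda)=\int\chi(t)t^{\lambda-1}dt$ satisfies, for some $\rho_\chi<1$,
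\begin{equation}
|\ha\chi(\lambda)|\le C\rho_\chi^{\Ree\lambda}e^{-|\Imm\lambda|^{2/3}},\qquad\Ree\lambda\ge\lambda_1.\label{Gevrey}
\end{equation}
Every Gevrey function of order less than $3/2$ with compact support in $(0,1)$ satisfies (\ref{Gevrey}). So test functions separate locally integrable functions on $\D\sem\{0\}$.

\begin{Theorem}[Block expansion]\label{expansion}
The function $Z=Z[A,M]$ is locally integrable on $\D\sem\{0\}$. For every test function $\Phi$,
\begin{equation}
\int Z\Phi\,d^2q=\frac1{\pi i}\int_{\lambda_1+i\R}\frac{C_A(\lambda)C_M(\lambda)}{R(\lambda)}\Big(\int\Phi\,\bF_\lambda\,d^2q\Big)d\lambda.\label{weak}
\end{equation}
\end{Theorem}

The algebra behind this formula is that of \cite{BJ,JSW}. The analytic difficulty is that the expansion of $A(\Omega;x)$ in $x$ need not converge when $\partial\Omega$ comes close to $0$. We avoid it by computing the moments of $Z$. After the change of variable $x=\phi^{-1}(z)$, these involve only power series that converge in all of $\D$.

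\subsection{Ward identities}
Write $\phi(z)=r^{-1}(z+p_1z^2+p_2z^3+\cdots)$. For $\tau\in\R$, let
\[\cP_\tau=\bigoplus_{l\in\N}r^{-2(\tau+l)}\,\C[p_1,\bar p_1,p_2,\bar p_2,\dots],\]
a space of functions of $\Omega$. Give $r^{-2\sigma}$, $p_j$ and $\bar p_j$ the weights $(\sigma,\sigma)$, $(j,0)$ and $(0,j)$. By Koebe's theorem, a function of weight $(h,h')$ is $O(r^{-h-h'})$.

For a Laurent polynomial $v$, move $\partial\Omega$ by $\mathrm{id}+tv$, and let $\partial_v$ be the holomorphic derivative in $t$ at $0$. With $V_k=\Res_0(v\,\phi'^2\phi^{-k-1})$, Schiffer's variational formula reads
\begin{equation}
\partial_v\phi=-\tfrac12V_1\phi-\sum_{k\ge2}V_k\phi^k,\qquad\partial_v\bar\phi=-\tfrac12V_1\bar\phi-\sum_{k\le0}V_k\bar\phi^{\,2-k}.\label{Schiffer}
\end{equation}
Let $L_m=\partial_v-\frac\cc{12}\Res_0(v\,S\phi)$ with $v=-z^{m+1}$, and let $\bar L_m$ be the conjugate operator. Since $V_k\in r^{k-1}\C[p_1,p_2,\dots]$, these operators preserve $\cP_\tau$. They form two commuting Virasoro representations with central charge $\cc$ (\cite{BJ,GQW}). The weights are the eigenvalues of $(L_0,\bar L_0)$.

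For $\sigma\in\tau+\N$, the function $r^{-2\sigma}$ is a highest weight vector. So it defines a homomorphism $\iota_\sigma:\cV_\sigma\otimes\cV_\sigma\to\cP_\tau$. Define $\psi_{\tau,j}$ by the formal series
\[\psi_\tau(x):=\phi'(0)^{\Delta_1}\phi'(x)^{\Delta_2}\phi(x)^{\tau-\Delta_{12}}=\sum_{j\ge0}\psi_{\tau,j}\,x^{\tau-\Delta_{12}+j}.\]

\begin{Lemma}\label{module}
Suppose that $\tau+\N$ contains no Kac weight. Then there are constants $e_l(\tau)$ such that
\begin{equation}
\psi_{\tau,j}\overline{\psi_{\tau,j'}}=\sum_{l=0}^{j\wedge j'}e_l(\tau)\,\iota_{\tau+l}(v_{j-l}\otimes v_{j'-l}),\qquad j,j'\in\N.\label{decomp}
\end{equation}
\end{Lemma}
\begin{proof}
The modules $\cV_{\tau+l}\otimes\cV_{\tau+l}$ are irreducible and pairwise non-isomorphic, so their direct sum embeds in $\cP_\tau$. The two spaces have the same finite dimension in each weight, so they are equal.

For $m\ge1$ we have $L_m\phi=z^{m+1}\phi'$ and $L_m\bar\phi=0$. Thus $L_m\psi_\tau=(x^{m+1}\partial_x+(m+1)\Delta_2x^m)\psi_\tau$, that is,
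\[L_m\psi_{\tau,j}=(\tau+j-m+m\Delta_2-\Delta_1)\psi_{\tau,j-m}.\]
The components of $\psi_{\tau,j}\overline{\psi_{\tau,j'}}$ in the $l$-th summand therefore satisfy (\ref{OPE}) in each factor, with $\lambda=\tau+l$. By irreducibility they are determined up to one constant.
\end{proof}

For $\sigma<0$, let $M^\sigma$ be the ``law'' of $D_\eta$ under $\one_{\{0\in D_\eta,\ 1\le r_\infty(\eta)\le e\}}r_\infty(\eta)^{-2\sigma}\cdot\mu^0$. This is a finite measure supported by $\{r\le1\}$, and $\int r^{-2\sigma}dM^\sigma=R(\sigma)$.

\begin{Lemma}\label{Ward}
Let $m\ge1$, and let $F\in\cP_\tau$ have weight $(h,h')$ with $h+h'+m\le0$. Then
\[\int L_{-m}F\,dM=(h+m\Delta_3-\Delta_4)\int F\,dM,\qquad\int L_{-m}F\,dM^\sigma=0.\]
The same formulas hold for $\bar L_{-m}$, with $h'$ in place of $h$.
\end{Lemma}
\begin{proof}
Let $G=F\,\vartheta(r/\delta)$, where $\vartheta$ is smooth, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. Let $v=z-z^{1-m}$ and $W_t=\mathrm{id}+tv$ on $U=\{|z|>\delta/8\}\cup\{\infty\}$. Then $W_t(1)=1$, $W_t'(1)=1+mt$ and $W_t'(\infty)=1+t$. The function $G$ vanishes unless $\Omega\supset\{|z|<\delta/4\}$. So for small $t$, (\ref{covariant}) gives
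\[
\int G(W_t\Omega)\,e^{\frac\cc2[\Lambda^*(\Omega^c,U^c)-\Lambda^*((W_t\Omega)^c,V_t^c)]}M(d\Omega)=\frac{|1+mt|^{2\Delta_3}}{|1+t|^{2\Delta_4}}\int G\,dM.
\]
Only domains that contain $\{|z|<\delta/5\}$ contribute on the left. At every small $t$, the derivative of the integrand is given by (\ref{variation}) and (\ref{Schiffer}), with $v\circ W_t^{-1}$ in place of $v$ and integrals over $\{|z|=\delta/6\}$ in place of residues. By the distortion theorem it is bounded uniformly in $\Omega$. We may therefore differentiate at $t=0$, which gives
\[\int(L_{-m}-L_0)G\,dM=(m\Delta_3-\Delta_4)\int G\,dM.\]
By (\ref{Schiffer}), $\partial_v\log r=O(r^{-m})$. So the terms in which $\vartheta$ is differentiated are bounded by $C\int_{\{r\le2\delta\}}r^{-h-h'-m}dM$, which tends to $0$ with $\delta$. This proves the first formula.

For the second, take $v=-z^{1-m}$. Then $W_t$ preserves $r_\infty$. By (\ref{restriction}), $M^\sigma$ satisfies (\ref{covariant}) for $W_t$ with prefactor $1$, and the same argument applies. Differentiating in $\bar t$ gives the statements for $\bar L_{-m}$.
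\end{proof}

\subsection{Moments and inversion}
\begin{proof}[Proof of Theorem \ref{expansion}]
Until the last step, assume that $b$ is bounded and has compact support in $(0,1)$. Put
\[\til b(\tau)=\int_\D b(|z|)|z|^{2(\Delta_{12}-\tau-1)}d^2z,\qquad G(\sigma)=16^{2(\sigma-\Delta_{12})}\frac{C_A(\sigma)C_M(\sigma)}{R(\sigma)}.\]

\emph{Step 1.} Let $\sigma<0$ be such that $\sigma+\Z$ contains no Kac weight. We show that $e_l(\sigma-l)\ge0$ and
\begin{equation}
\sum_{l\ge0}\til b(\sigma-l)\,e_l(\sigma-l)=\frac{2\pi C_A(\sigma)}{R(\sigma)}.\label{reference}
\end{equation}
Integrate (\ref{decomp}) against $M^\sigma$, with $\tau=\sigma-l$ and $j=j'=l$. By Lemma \ref{Ward} only the last term survives. So
\[e_l(\sigma-l)R(\sigma)=\int|\psi_{\sigma-l,l}|^2\,dM^\sigma\ge0.\]
Let $f=\phi^{-1}$. Residues are invariant under a change of variable, and so
\[r^{-\Delta_1}f'(z)^{1-\Delta_2}f(z)^{\Delta_{12}-\sigma-1}=\sum_{l\ge0}\psi_{\sigma-l,l}\,z^{\Delta_{12}-\sigma-1+l},\qquad z\in\D.\]
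Substitute $x=f(z)$ and apply Parseval's identity on circles. This gives
\[\sum_l\til b(\sigma-l)|\psi_{\sigma-l,l}|^2=\int A(\Omega;x)|x|^{2(\Delta_{12}-\sigma-1)}d^2x.\]
Integrate against $M^\sigma$, and rescale the loop by $1/x$. The right side becomes
\[\int\one_{\{0\in D_\eta\}}A(D_\eta;1)\,r_\infty^{-2\sigma}\Big(\int\one_{\{1\le r_\infty/|x|\le e\}}\frac{d^2x}{|x|^2}\Big)\mu^0(d\eta)=2\pi C_A(\sigma).\]
This proves (\ref{reference}).

\emph{Step 2.} For $k\in\N$, let $\ha Z_k(\lambda)=\int_\D Z(q)|q|^{2(\Delta_{12}-\lambda-1)}q^k\,d^2q$. Let $\lambda<0$ be such that $\lambda+\Z$ contains no Kac weight. We show that
\begin{equation}
\ha Z_k(\lambda)=2\pi\sum_{j\ge k}G(\lambda-j)H_{j-k}(\lambda-j)H_j(\lambda-j).\label{moment}
\end{equation}
The map $g=q_\Omega\circ f$ is univalent in $\D$, with $g'(0)=r/16$. Expand
\[u_\lambda(z):=r^{-\Delta_1}f'(z)^{-\Delta_2}g(z)^{\Delta_{12}-\lambda-1}g'(z)=\sum_{\tau\in\lambda-\N}c_{\lambda,\tau}\,z^{\Delta_{12}-\tau-1}.\]
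Again by invariance of residues, $c_{\lambda,\tau}$ is the coefficient of $q^{\lambda-\Delta_{12}}$ in $\psi_\tau(x(q))$. By the distortion theorem, $|u_\lambda(z)|\le Cr^{-\lambda}$ when $|z|$ is in the support of $b$. So $\ha Z_k(\lambda)$ converges absolutely, and the substitution $q=g(z)$ gives
\[
\ha Z_k(\lambda)=\iint b(|z|)\,u_{\lambda-k}\overline{u_\lambda}\,d^2z\,dM=\sum_{\tau\in\lambda-k-\N}\til b(\tau)\int c_{\lambda-k,\tau}\overline{c_{\lambda,\tau}}\,dM.
\]
Comparing Lemma \ref{Ward} with (\ref{omega}), we have $\int\iota_\sigma(v\otimes v')\,dM=C_M(\sigma)\omega(v)\omega(v')$ whenever $v$ and $v'$ have nonpositive weights. Only weights at most $\lambda$ occur here. By (\ref{decomp}) and the definition of $H_j$,
\[
\ha Z_k(\lambda)=\sum_{\sigma\in\lambda-k-\N}\ \sum_{l\ge0}\til b(\sigma-l)\,e_l(\sigma-l)\,C_M(\sigma)\,16^{2(\sigma-\Delta_{12})}H_{\lambda-k-\sigma}(\sigma)H_{\lambda-\sigma}(\sigma).
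\]
We have reordered a double sum by setting $\sigma=\tau+l$. For $k=0$ this is allowed because all terms are nonnegative. For $k>0$ the sum converges absolutely, by the Cauchy--Schwarz inequality and the case $k=0$ at $\lambda$ and $\lambda-k$. Now (\ref{reference}) gives (\ref{moment}).

\emph{Step 3.} We extend (\ref{moment}) to $\Ree\lambda\le\lambda_1$. If $A(D_\eta;1)\ne0$, then $|\phi(1)|$ is bounded away from $1$. By Koebe's theorems, $D_\eta$ then contains $1$ and a disk around $0$ of radius $\delta=\delta(b)>0$. Hence $r_\infty(\eta)\le4/(1+\delta)$. Together with $r\le4$ and (\ref{R}), this gives
\[|G(\sigma)|\le(1+\delta)^{2\Ree\sigma}e^{C\sqrt{|\sigma|}},\qquad\Ree\sigma\le\lambda_1.\]
Every such $\sigma$ is $\Delta(P)$ with $\Imm P\ge p$. Apply Proposition \ref{growth} with $\rho(1+\delta)>1$. The series (\ref{moment}) then converges locally uniformly, and the sum of the absolute values of its terms is at most $e^{C\sqrt{|\lambda|}}$. So (\ref{moment}) holds for $\Ree\lambda\le\lambda_1$ by analytic continuation.

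\emph{Step 4.} Let $\Phi=\chi(|q|^2)|q|^{2\Delta_{12}-2}q^k$; the conjugate case is symmetric. Mellin inversion and (\ref{moment}) give
\begin{align*}
\int Z\Phi\,d^2q&=\frac1{2\pi i}\int_{\lambda_1+i\R}\ha\chi(\lambda)\ha Z_k(\lambda)\,d\lambda\\
&=\frac1i\sum_{j\ge k}\int_{\lambda_1-j+i\R}\ha\chi(\sigma+j)\,G(\sigma)H_{j-k}(\sigma)H_j(\sigma)\,d\sigma.
\end{align*}
By (\ref{Gevrey}) we may move each contour to $\lambda_1+i\R$. By Proposition \ref{growth} with $\rho^2>\rho_\chi$, we may then sum under the integral. Since
\begin{equation}
\int\Phi\,\bF_\sigma\,d^2q=\pi\,16^{2(\sigma-\Delta_{12})}\sum_{j\ge k}\ha\chi(\sigma+j)H_{j-k}(\sigma)H_j(\sigma),\label{tested}
\end{equation}
we obtain (\ref{weak}).

\emph{Step 5.} Approximate a general $b$ from below by bounded functions with compact support. On the contour, the approximations of $C_A$ converge pointwise and are bounded by $C_A(\lambda_1)$. The rest of the integrand in (\ref{weak}) is at most $\exp(C\sqrt{|\lambda|}-|\Imm\lambda|^{2/3})$. So the right side converges. For $k=0$ the left side converges monotonically, which shows that $Z$ is locally integrable. For other $k$ it then converges by domination.
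\end{proof}

\section{Four-Point Functions}\label{Four}
Take $(z_1,z_2,z_3,z_4)=(0,x,1,\infty)$. By the Palm formula, $\eta_4$ and the loops inside it can be sampled as follows. Take $\eta$ from $\mu^0$, restricted to loops that surround $z_1,z_2,z_3$. Take a nested CLE in $D_\eta$, and restrict to the event that none of its loops surrounds all three points. We generate this CLE by the exploration tree, started as in Section \ref{Distortion}.

The three points are eventually separated. Since the branching is binary, exactly two of them stay together at the first splitting that separates them. Let $\mathcal E_{12}$ be the event that these two are $z_1$ and $z_2$, and let $\Omega$ be the domain that contains them. For $q$ with $x(q)=x$, let $\mathcal E_{12}(q)=\mathcal E_{12}\cap\{q_\Omega(x)=q\}$.

\begin{Theorem}[One isotopy class]\label{term}
Let $k\in\N$, $\Delta_i<\Delta_*$, $q\in\D\sem\{0\}$ and $x=x(q)$. Then, for all large $p$,
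\[\EE\Big[\prod_{i=1}^4r_i^{-2\Delta_i};\ \mathcal E_{12}(q),\ N=k\Big]=S_k(P_1,P_2,P_3,P_4;q).\]
\end{Theorem}

We first bound the integrand.

\begin{Lemma}\label{Stirling}
Let $(\Delta_1,\dots,\Delta_4)$ range over a small complex neighborhood of a compact subset of $(-\infty,\Delta_*)^4$. There are $p$ and $C$ such that, for $\Imm P\ge p$, the function
\[16^{2P^2}E_k(P)\sin(2\pi P/\beta)\,\cC(P_1,P_2,P)\,\cC(P,P_3,P_4)\]
is holomorphic in $(P,\Delta_1,\dots,\Delta_4)$ and is bounded by $e^{C|P|\log|P|}$.
\end{Lemma}
\begin{proof}
The function is even in each $P_i$. The function $\Gamma_\beta$ has no zeros, and its poles are real and nonpositive. Since $\frac1{4\beta}<\frac\beta2$, holomorphy follows once $p$ is large. We use Stirling's formula
\[\log\Gamma_\beta(\tfrac Q2+z)=-\tfrac12z^2\log z+\tfrac34z^2+O(|z|),\qquad|\Imm z|\ge1.\]
For $\Ree z\ge0$ this is classical (\cite{Spr}). It extends to $\Ree z<0$ by $O(|z|)$ applications of $\Gamma_\beta(z+\beta)=\sqrt{2\pi}\,\beta^{\beta z-1/2}\Gamma_\beta(z)/\Gamma(\beta z)$, each of which adds an error $O(1)$. In (\ref{DOZZ}) the quadratic terms cancel except for $-4P^2\log2$. So $16^{P^2}\cC(P_1,P_2,P)=e^{O(|P|\log|P|)}$, and similarly for the other factor. By Cauchy's estimate, $I=O(|P|\log|P|)$. The trigonometric factors are at most $e^{C|P|}$.
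\end{proof}

On $\R+ip$ the factor $|q|^{2P^2}$ has Gaussian decay. By Lemma \ref{Stirling} and Proposition \ref{growth}, the integral (\ref{S}) therefore converges absolutely and locally uniformly. It is independent of large $p$, continuous in $q$, and holomorphic in the $\Delta_i$ near $(-\infty,\Delta_*)^4$.

\begin{proof}[Proof of Theorem \ref{term}]
Denote the left side by $Z_k(q)$. Assume first that all $\Delta_i\le0$.

For a nested CLE in $\Omega\ni0,x$, let $A_k(\Omega;x)$ be the expectation of $r_1^{-2\Delta_1}r_2^{-2\Delta_2}$ on the event that exactly $k$ loops surround both points. Here $r_1$ and $r_2$ refer to the outermost loops around $0$ alone and $x$ alone. Let $A_{-1}=0$. By conformal invariance, $A_k$ has the form (\ref{A}).

By the Palm formula, the loop selected in $C_{A_k}$ is the $(k+1)$-st loop that separates $\{0,1\}$ from $\infty$, counted towards $\infty$. Proposition \ref{known} (i, iii) gives
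\begin{equation}
C_{A_k}(\lambda)=(n/w)^k\,\cC(P_1,P_2,P).\label{CA}
\end{equation}

On $\mathcal E_{12}$, the splitting is the one at the time $T$ of Section \ref{Distortion}, and $x\in\Omega$. The loops counted by $N$ are the loops in $\Omega$ around $0$ and $x$, together with $\partial\Omega$ if the type is $1$. If the type is $2$, then $\eta_3=\partial\Omega'$. Otherwise $\eta_3$ is the outermost loop around $1$ in $\Omega'$. By the Markov property at $T$,
\[Z_k=Z\Big[A_k,\ \frac n{w_3}M_0+M_2\Big]+Z\Big[A_{k-1},\ \frac n{w_3}M_1\Big].\]
Both measures are covariant by Proposition \ref{cov}. Let $\pi_1=\cot(2\pi\beta P)I(P,P_3,P_4)$. By (\ref{three}) and Theorem \ref{split}, their three-point functions are $\frac wn(1-\pi_1)\cC(P,P_3,P_4)$ and $\pi_1\cC(P,P_3,P_4)$. Moreover,
\[\Big(\frac nw\Big)^k\frac wn(1-\pi_1)+\one_{\{k\ge1\}}\Big(\frac nw\Big)^{k-1}\pi_1=E_k(P).\]
So Theorem \ref{expansion} and (\ref{CA}) give, for every test function $\Phi$,
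\[
\int Z_k\Phi\,d^2q=\frac1{\pi i}\int_{\lambda_1+i\R}\frac{E_k(P)\,\cC(P_1,P_2,P)\,\cC(P,P_3,P_4)}{R(\lambda)}\Big(\int\Phi\,\bF_\lambda\,d^2q\Big)d\lambda.
\]

Consider the region between this line and the parabola $\{\Imm P=p\}$. By Lemma \ref{Stirling}, (\ref{Gevrey}) and (\ref{tested}), the integrand there is at most
\[\rho_\chi^{\Ree\lambda}\exp\big(C|P|\log|P|-|\Imm\lambda|^{2/3}\big).\]
So we may move the contour to the parabola. By (\ref{R}),
\[\frac{d\lambda}{\pi iR(\lambda)}=\frac{\beta\tan(\pi\beta^2)}{i\sin(\pi/\beta^2)}\sin\Big(\frac{2\pi P}\beta\Big)dP.\]
Fubini's theorem gives $\int Z_k\Phi=\int S_k\Phi$. Hence $Z_k=S_k$ almost everywhere.

The function $Z_k$ is continuous. Indeed, as long as $x(q)$ moves inside $\eta_2$, the loops $\eta_i$, the number $N$ and the event $\mathcal E_{12}(q)$ do not change, and $r_2$ varies continuously. The radii are locally bounded, so bounded convergence applies. Thus $Z_k=S_k$ everywhere.

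Now let $\Delta_i<\Delta_*$ be arbitrary, and replace each $\Delta_i$ by $\Delta_i-t$. As a function of $t$, $Z_k(q)$ is the Laplace transform of a positive measure whose support is bounded below. For large $t$ it equals $S_k$, which is holomorphic in a neighborhood of $t\in[0,\infty)$. By Landau's theorem, such a transform is singular at its abscissa of convergence. So the abscissa is negative, and the equality holds at $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{McShane}]
Part (i) follows from the discussion after Lemma \ref{Stirling} and from Theorem \ref{term}. For (ii), split the expectation according to the pair $\{z_i,z_j\}$ that stays together, and then according to $q$. Apply Theorem \ref{term} after the map $z\mapsto(z-z_i)/(z_l-z_i)$. This map divides $r_1,r_2,r_3$ by $|z_l-z_i|$ and multiplies $r_4$ by $|z_l-z_i|$, which gives (\ref{four}). The corollary is the statement $\sum_k\PP[N=k]=1$.
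\end{proof}

\begin{Remark}
Let all $\Delta_i=0$. The integrand of $\sum_kS_k$ has its first positive pole at $P=P_0$, where the residue contributes $1$ as $q\to0$. The poles at $w=0$ cancel between $k=0$ and $k\ge1$. The next pole comes from the cotangent at $P=\frac1{2\beta}$, where $2\Delta(P)=1-2/\kappa$. This is the codimension of the trunk, which is an SLE$_{16/\kappa}$-type curve. It is the exponent that one expects for the probability that the exploration passes between two nearby points.
\end{Remark}

\begin{Remark}\label{Liouville}
Give a configuration the weight $n^{-N}\binom N{N/2}$ if $N$ is even, and $0$ otherwise. By (\ref{E}), the resulting kernel is
\[\frac{iw(P)}n\cot(2\pi\beta P)\big(1+iI(P,P_3,P_4)\big).\]
Without the factor $1+iI$, a single integral (\ref{S}) is, up to normalization, the four-point function of $\cc\le1$ Liouville theory \cite{RS}. In view of \cite{Full} and of Mirzakhani's identity, we expect the sum over all classes with this factor to equal that single integral. We have not proved this. Theorem \ref{main} reduces it to an identity between explicit functions.
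\end{Remark}

\begin{Remark}\label{cluster}
After multiplication by $\prod_iw(P_i)$, each term $S_0$ has a finite limit as all $\Delta_i\uparrow\Delta_*$. The sum of these limits should be the renormalized probability that the four points lie in one cluster. We have not justified the exchange of the limit and the sum.
\end{Remark}

\appendix
\section{Growth of Conformal Blocks}
We prove Proposition \ref{growth}. We insert a degenerate field, solve the resulting BPZ equation in elliptic coordinates, and then remove the field by fusion. The passage to a heat equation on the torus is from \cite{FLNO}. Let $\lambda=\Delta(P)$ with $\Imm P\ge1$. Constants $C$ do not depend on $P$.

\emph{Step 1: the five-point block.} Put
\[\delta=\frac{3\beta^2-2}4,\qquad s_0=\frac{1-\beta^2}2,\qquad P_5=P_3-\frac\beta2,\qquad\Delta_5=\Delta(P_5),\qquad s_\pm=s_0\pm\beta P_5.\]
Each $H_j$ is a polynomial in $P_5$. By the maximum principle, it suffices to treat $P_5$ on a large circle that avoids $(4\beta)^{-1}\Z$.

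Let $\langle\cdot\rangle$ be the functional on $\cV_\lambda$ with the degenerate weight $\delta$ at $y$, the weight $\Delta_5$ at $1$, and the weight $\Delta_4$ at $\infty$. It is given by
\[
\langle v_0\rangle=y^{s_0+\beta P}(1-y)^{s_+}\,{}_2F_1\big(\tfrac12+\beta(P+P_5+P_4),\tfrac12+\beta(P+P_5-P_4);1+2\beta P;y\big)
\]
and, for $L_0v=hv$ and $m\ge1$,
\begin{equation}
\langle L_{-m}v\rangle=\big[h+m\Delta_5-\Delta_4+(y-y^{1-m})\partial_y+\delta(1+(m-1)y^{-m})\big]\langle v\rangle.\label{five}
\end{equation}
The formal series $\Psi=x^{\lambda-\Delta_{12}}\sum_j\langle v_j\rangle x^j$ lies in $y^{s_0+\beta P}x^{\lambda-\Delta_{12}}\C[[y,x/y]]$. With $\Pi=y(y-1)(y-x)$, it satisfies the BPZ equation \cite{BPZ}
\[\big[\beta^{-2}\Pi\,\partial_y^2+(2y-1)(y-x)\partial_y+x(1-x)\partial_x-\mathcal U\big]\Psi=0,\]
where
\[
\mathcal U=\Pi\Big(\frac{\Delta_1}{y^2}+\frac{\Delta_2}{(y-x)^2}+\frac{\Delta_5}{(y-1)^2}\Big)-(\delta+\Delta_{12}+\Delta_5-\Delta_4)(y-x).
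\]

Near $y=1$ we have $\Psi=(1-y)^{s_+}\Psi_++(1-y)^{s_-}\Psi_-$, where the coefficients of $\Psi_\pm$ are holomorphic for $|y-1|<1$. Since $\Delta_5+s_++\delta=\Delta_3$, the recursion (\ref{five}) acts on the leading coefficient of the first part as (\ref{omega}) does. The hypergeometric connection formula gives
\begin{equation}
\Psi_+|_{y=1}=K(P)F_\lambda(x),\qquad K(P)=\frac{\Gamma(1+2\beta P)\Gamma(-2\beta P_5)}{\prod_\pm\Gamma(\frac12+\beta(P-P_5\pm P_4))}.\label{fusion}
\end{equation}
By the duplication formula and Stirling's formula, $|K(P)|\ge e^{-C|P|}$ for $\Imm P\ge p_0$, if $p_0$ is large.

\emph{Step 2: elliptic coordinates.} Let $x=x(q)$ and $y=\theta_2^2\,\theta_4(u)^2/(\theta_3^2\,\theta_1(u)^2)$. Then $(\partial_uy)^2=4\theta_3^4\Pi$ and $q\partial_qx=\theta_3^4x(1-x)$. The series $\til\Psi=(16q)^{\Delta_{12}-\lambda}\Psi$ therefore satisfies
\begin{equation}
\Big[\frac1{4\beta^2}\partial_u^2+B\,\partial_u+q\partial_q+\lambda-\Delta_{12}-\theta_3^4\mathcal U\Big]\til\Psi=0,\label{heat}
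\end{equation}
where
\[B=\frac{\theta_3^4\big((2y-1)(y-x)-\partial_y\Pi/(2\beta^2)\big)-q\partial_qy}{\partial_uy}.\]
Put $X=e^{2iu}$ and $Y=q/X$. By the product formulas for theta functions, the functions
\[-\frac y{4X},\qquad-\frac{x/y}{4Y},\qquad1-y,\qquad1-\frac xy\]
are holomorphic and nonvanishing for $(X,Y)\in\D^2$, and equal $1$ at the origin. So $B$ and $\mathcal U$ are holomorphic in $\D^2$. Their values at the origin are $B_0=(\beta^{-2}-1)/(2i)$ and $-\Delta_{12}$.

The function $B$ is odd and $\pi$-periodic in $u$. Its real poles are simple, and lie at $0$ and $\pi/2$ modulo $\pi$. The residues are $\frac34\beta^{-2}-1$ and $\frac12-\frac14\beta^{-2}$. So the mean of $B$ on a horizontal line just above $\R$ equals $B_0$ for all $q$. It follows that $B-B_0=\partial_u\Theta$ for some $\Theta$ that is holomorphic in $\D^2$ and vanishes at the origin. Write
\[\til\Psi=(-4X)^{s_0+\beta P}e^{-2\beta^2\Theta}\,\Xi,\qquad\Xi=\sum_{i,j\ge0}\Xi_{ij}X^iY^j,\qquad\Xi_{00}=1.\]
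Then (\ref{heat}) becomes
\begin{equation}
d_{ij}\Xi_{ij}=(\mathcal W\,\Xi)_{ij},\qquad d_{ij}=\beta^{-2}(i-j)(i-j+2\beta P)-j.\label{recursion}
\end{equation}
Here $\mathcal W$ is holomorphic in $\D^2$, vanishes at the origin, and does not depend on $P$.

\emph{Step 3: convergence in the bidisk.} If $i\ne j$, then $|d_{ij}|\ge2|i-j|/\beta$, as one sees from the imaginary part. If $i=j\ge1$, then $|d_{ij}|\ge1$. So $|d_{ij}|\ge1$ for $(i,j)\ne(0,0)$.

Fix $\rho'<1$, and let $\|\Xi\|=\sum|\Xi_{ij}|\rho'^{\,i+j}$. If $|d_{ij}|<2\|\mathcal W\|$, then $|i-j|\le C$, and hence $i+j\le m_0:=\lceil C|P|\rceil$. Let $\Sigma_m$ be the norm of the part of $\Xi$ of degree at most $m$. By (\ref{recursion}),
\[\Sigma_m\le(1+\|\mathcal W\|)\Sigma_{m-1}\quad(m\ge1),\qquad\Sigma_m\le\Sigma_{m_0}+\tfrac12\Sigma_m\quad(m\ge m_0).\]
Thus $\|\Xi\|\le2(1+\|\mathcal W\|)^{m_0}\le e^{C|P|}$.

\emph{Step 4: fusion.} Fix $\rho<1$, and write $u=\pi/2+t$, so that $y=1$ at $t=0$. Choose $t_0<\pi/4$ with $\rho e^{2t_0}<1$. The coefficients of (\ref{heat}) are holomorphic near $\{|t|=t_0,\ |q|\le\rho\}$.

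Reduce $\til\Psi$ modulo $q^{j+1}$, and give polynomials in $q$ the norm $\sum|a_l|\rho^l$. By Step 3, the norms of $\til\Psi$ and $\partial_t\til\Psi$ at $t=it_0$ are at most $e^{C|P|}$. The operator $q\partial_q$ has norm at most $j$. So on the circle $|t|=t_0$, (\ref{heat}) gives
\[\|\partial_t^2\til\Psi\|\le C\|\partial_t\til\Psi\|+C(j+|P|^2)\|\til\Psi\|.\]
Apply Gronwall's inequality to $\|\partial_t\til\Psi\|+\sqrt{j+|P|^2}\,\|\til\Psi\|$. It shows that $\|\til\Psi\|\le e^{C(|P|+\sqrt j)}$ along two full turns around the circle.

Now $1-y$ is $t^2$ times a nonvanishing holomorphic function, which equals $-\theta_4^4$ at $t=0$. So $\til\Psi=t^{2s_+}\til\Psi_++t^{2s_-}\til\Psi_-$, where the coefficients of $\til\Psi_\pm$ are holomorphic for $|t|\le t_0$. One turn multiplies the two terms by $e^{4\pi is_\pm}$. These numbers differ because $4\beta P_5\notin\Z$. Hence each term satisfies the same bound on the circle. By Cauchy's formula, so does $\til\Psi_+$ at $t=0$. By (\ref{fusion}),
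\[\til\Psi_+|_{t=0}=K(P)\,(-\theta_4^4)^{s_+}H_\lambda(q).\]
Since $\theta_4$ has no zeros in $\D$, we get $|H_j(\lambda)|\le\rho^{-j}e^{C(|P|+\sqrt j)}$. As $\rho<1$ is arbitrary, the factor $e^{C\sqrt j}$ can be absorbed. This proves Proposition \ref{growth}.\qed

\begin{thebibliography}{00}
\bibitem{ACSW1} Morris Ang, Gefei Cai, Xin Sun and Baojun Wu. SLE loop measure and Liouville quantum gravity. arXiv:2409.16547.
\bibitem{ACSW2} Morris Ang, Gefei Cai, Xin Sun and Baojun Wu. Integrability of conformal loop ensemble: imaginary DOZZ formula and beyond. arXiv:2107.01788.
\bibitem{AHS1} Morris Ang, Nina Holden and Xin Sun. The SLE loop via conformal welding of quantum disks. {\it Electron.\ J.\ Probab.}, 28, 2023.
\bibitem{AHS2} Morris Ang, Nina Holden and Xin Sun. Integrability of SLE via conformal welding of random surfaces. {\it Comm.\ Pure Appl.\ Math.}, 77, 2024.
\bibitem{ARS} Morris Ang, Guillaume Remy and Xin Sun. FZZ formula of boundary Liouville CFT via conformal welding. arXiv:2104.09478.
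\bibitem{BJ} Guillaume Baverez and Antoine Jego. The CFT of SLE loop measures and the Kontsevich--Suhov conjecture. arXiv:2407.09080.
\bibitem{BPZ} A.\ A.\ Belavin, A.\ M.\ Polyakov and A.\ B.\ Zamolodchikov. Infinite conformal symmetry in two-dimensional quantum field theory. {\it Nucl.\ Phys.\ B}, 241:333--380, 1984.
\bibitem{BD} St\'ephane Benoist and Julien Dub\'edat. An SLE$_2$ loop measure. {\it Ann.\ Inst.\ H.\ Poincar\'e Probab.\ Stat.}, 52:1406--1436, 2016.
\bibitem{Ber} Jean Bertoin. {\it L\'evy Processes}. Cambridge University Press, 1996.
\bibitem{CJSW} Gefei Cai, Shengzhi Jin, Xin Sun and Baojun Wu. Correlation functions of 2D critical models via a KPZ relation for conformal blocks. arXiv:2611.32485.
\bibitem{CEMR} Scott Collier, Lorenz Eberhardt, Beatrix M\"uhlmann and Victor A.\ Rodriguez. The Virasoro minimal string. arXiv:2309.10846.
\bibitem{DKRV} Fran\c cois David, Antti Kupiainen, R\'emi Rhodes and Vincent Vargas. Liouville quantum gravity on the Riemann sphere. {\it Comm.\ Math.\ Phys.}, 342:869--907, 2016.
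\bibitem{EK} Bertrand Eynard and Charlotte Kristjansen. Exact solution of the $O(n)$ model on a random lattice. {\it Nucl.\ Phys.\ B}, 455:577--618, 1995.
\bibitem{FLNO} V.\ A.\ Fateev, A.\ V.\ Litvinov, A.\ Neveu and E.\ Onofri. A differential equation for a four-point correlation function in Liouville field theory and elliptic conformal blocks. {\it J.\ Phys.\ A}, 42:304011, 2009.
\bibitem{FL} Laurence S.\ Field and Gregory F.\ Lawler. Reversed radial SLE and the Brownian loop measure. {\it J.\ Stat.\ Phys.}, 150:1030--1062, 2013.
\bibitem{Full} Full conformal field theory of two-dimensional critical loop models. Preprint, arXiv:2612.13145.
\bibitem{GQW} Maria Gordina, Wei Qian and Yilin Wang. Infinitesimal conformal restriction and unitarizing measures for Virasoro algebra. arXiv:2407.09426.
\bibitem{JSW} Shengzhi Jin, Xin Sun and Baojun Wu. Disk 2-point functions for conformal loop ensemble: a derivation from the SLE loop CFT. arXiv:2611.27767.
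\bibitem{KW} Antti Kemppainen and Wendelin Werner. The nested simple conformal loop ensembles in the Riemann sphere. {\it Probab.\ Theory Related Fields}, 165:835--866, 2016.
\bibitem{KS} Maxim Kontsevich and Yuri Suhov. On Malliavin measures, SLE, and CFT. {\it Proc.\ Steklov Inst.\ Math.}, 258:100--146, 2007.
\bibitem{LSW} Gregory F.\ Lawler, Oded Schramm and Wendelin Werner. Conformal restriction: the chordal case. {\it J.\ Amer.\ Math.\ Soc.}, 16:917--955, 2003.
\bibitem{LW} Gregory F.\ Lawler and Wendelin Werner. The Brownian loop soup. {\it Probab.\ Theory Related Fields}, 128:565--588, 2004.
\bibitem{McS} Greg McShane. Simple geodesics and a series constant over Teichm\"uller space. {\it Invent.\ Math.}, 132:607--632, 1998.
\bibitem{MSW1} Jason Miller, Scott Sheffield and Wendelin Werner. CLE percolations. {\it Forum Math.\ Pi}, 5:e4, 2017.
\bibitem{MSW2} Jason Miller, Scott Sheffield and Wendelin Werner. Simple conformal loop ensembles on Liouville quantum gravity. {\it Ann.\ Probab.}, 50:905--949, 2022.
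\bibitem{Mir} Maryam Mirzakhani. Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces. {\it Invent.\ Math.}, 167:179--222, 2007.
\bibitem{NRJ} Rongvoram Nivesvivat, Sylvain Ribault and Jesper L.\ Jacobsen. Critical loop models are exactly solvable. arXiv:2311.17558.
\bibitem{Rib} Sylvain Ribault. Diagonal fields in critical loop models. arXiv:2209.09706.
\bibitem{RS} Sylvain Ribault and Raoul Santachiara. Liouville theory with a central charge less than one. {\it J.\ High Energy Phys.}, 2015(8):109.
\bibitem{SSW} Oded Schramm, Scott Sheffield and David B.\ Wilson. Conformal radii for conformal loop ensembles. {\it Comm.\ Math.\ Phys.}, 288:43--53, 2009.
\bibitem{She} Scott Sheffield. Exploration trees and conformal loop ensembles. {\it Duke Math.\ J.}, 147:79--129, 2009.
\bibitem{SW} Scott Sheffield and Wendelin Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. {\it Ann.\ Math.}, 176:1827--1917, 2012.
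\bibitem{Spr} Mauro Spreafico. On the Barnes double zeta and Gamma functions. {\it J.\ Number Theory}, 129:2035--2063, 2009.
\bibitem{Wer} Wendelin Werner. The conformally invariant measure on self-avoiding loops. {\it J.\ Amer.\ Math.\ Soc.}, 21:137--169, 2008.
\bibitem{WW} Wendelin Werner and Hao Wu. On conformally invariant CLE explorations. {\it Comm.\ Math.\ Phys.}, 320:637--661, 2013.
\bibitem{Zhan} Dapeng Zhan. SLE loop measures. {\it Probab.\ Theory Related Fields}, 179:345--406, 2021.
\end{thebibliography}
\end{document}
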